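# Closed Expressions for the Universal Series in the Göttsche–Yau–Zaslow Formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Göttsche–Yau–Zaslow formula expresses the numbers of nodal curves on a surface through quasi-modular forms and two further power series $B_1$, $B_2$, which have been accessible through recursions and sums over graphs. We give closed expressions for both series in terms of logarithmic derivatives of Jacobi theta functions. They are obtained by successive degenerations of a combinatorial series. The generating function of floor diagrams degenerates to the equilibrium of a semi-infinite Calogero–Moser chain. We find the tau function of this chain explicitly, and $B_1$, $B_2$ arise from a normalized limit of its coefficients.

*Key words:* Severi degrees; floor diagrams; Calogero–Moser system; tau functions

*Mathematics Subject Classification:* 14N10; 14T90; 37J70; 33E05

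## 1 Introduction

Let $S$ be a smooth complex projective surface with canonical class $K$, and let $L$ be a sufficiently ample line bundle. The number of curves with $\delta$ nodes in a general $\delta$-dimensional subsystem of $|L|$ is a universal polynomial $T_\delta$ in $L^2$, $LK$, $K^2$, $c_2(S)$, and

$$\sum_{\delta\ge0}T_\delta\,(DG_2)^\delta=\frac{(DG_2/q)^{\chi(L)}\,B_1(q)^{K^2}B_2(q)^{LK}}{(\Delta\,D^2G_2/q^2)^{\chi(\mathcal O_S)/2}}. \tag{1.1}$$

Here $D=q\,d/dq$, $G_2=-\frac1{24}+\sum_{n\ge1}\sigma_1(n)q^n$ and $\Delta=q\prod_{n\ge1}(1-q^n)^{24}$. This was conjectured by Göttsche [G] and proved by Tzeng [T]. Another proof of universality is given in [KST]. The quasi-modular factors come from K3 surfaces [BL].

The series $B_1$, $B_2$ cannot be seen on surfaces with trivial canonical class, and their determination has been a problem since [G]. Göttsche computed the first coefficients

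$$B_1=1-q-5q^2+39q^3-\cdots,\qquad B_2=1+5q+2q^2+35q^3-\cdots$$

from the Caporaso–Harris recursion. Floor diagrams [BM, FM, AB] gave another algorithm. Building on [BCK, Li], Liu and Osserman [LO] expressed both series through sums over graphs called templates, whose number grows with the order. For the analogous Segre and Verlinde series of Hilbert schemes, Göttsche and Mellit [GM] proved a constant term formula for the $LK$ factor and conjectured a formula for the $K^2$ factor. As far as we know, no closed expression for $B_1$ or $B_2$ has been published. In this paper we give one for each.

Put

$$U(X)=\sum_{n\ge1}\frac{q^{(n-1)/2}}{1-q^n}\,\frac{X^n-X^{-n}}{X-X^{-1}},\qquad V(X)=1+2\,\frac{1-X}{1+X}\sum_{n\ge1}\frac{q^n}{1-q^n}\,(X^n-X^{-n}).$$

Up to elementary factors, these are the logarithmic derivatives of the Jacobi functions $\theta_4$ and $\theta_1$. Both are power series in $q^{1/2}$ with constant term $1$ and Laurent polynomial coefficients. Write

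$$\log U=u_0+\sum_{n\ge1}u_n(X^n+X^{-n}),\qquad \log V=v_0+\sum_{n\ge1}v_n(X^n+X^{-n}),$$

$$\alpha_n=nu_n-\frac{1+(-1)^n}2,\qquad \beta_n=nv_n+\frac{1-(-1)^n}2 .$$

**Theorem 1.1.** *The series in* (1.1) *are given by*

$$\log B_2=u_0+v_0,$$

$$\log B_1=\sum_{n\ge1}\frac1{2n}\left(1-\frac{(1+q^n)(\alpha_n^2+\beta_n^2)+4q^{n/2}\alpha_n\beta_n}{1-q^n}\right).$$

Our successive limits resemble those that Matsuhira and Nagoya [MN] used for $q$-Painlevé tau functions. They start from an explicit combinatorial series for a larger problem, multiply it by normalizing factors, and send one parameter at a time to infinity. The series then converges term by term, and the equations it satisfies pass to the limit. Here the parameters are integers and the limits are $q$-adic, so no formula of [MN] is needed. The parameters are the bidegree $(a,b)$ of a curve in $\mathbb P^1\times\mathbb P^1$ and its multiplicity $m$ at a point:

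$$\text{floor diagrams}\ \xrightarrow{\ b\to\infty\ }\ \text{chain between two walls}\ \xrightarrow{\ a\to\infty\ }\ \text{chain with one wall}\ \xrightarrow{\ m\to\infty\ }\ B_1,\ B_2 .$$

Several ideas are borrowed. The comparison of toric surfaces with (1.1) follows [LO]. The matrices in Section 4 come from the Lax pair of the Calogero–Moser system [Mo] and its rank one description [KKS]. Their realization on a function space is modeled on the singular integral operators of Pincus [P]. The resulting multiple integral is of the Cauchy two-matrix type [BGS].

Section 2 collects the known results that we use. Section 3 treats the first two limits. In Section 4 we solve the limiting chain, and in Section 5 we take the last limit.

*Notations.* We write $\epsilon=q^{1/2}$, $\mathcal R=\mathbb Q[[\epsilon]]$, $t_m=m(m+1)/2$ and

$$s=DG_2=\sum_{n\ge1}\frac{n^2q^n}{(1-q^n)^2}=q+O(q^2).$$

The $m$-th elementary symmetric function is $e_m$. A prime means $X\,d/dX$, and $\mathrm{CT}$ is the constant term. We set

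$$\rho_n(X)=X^n-X^{-n},\qquad \gamma_n(X)=X^n+X^{-n},$$

so that $\mathrm{CT}\,\rho_n\rho_k$ is $-2$ for $n=k$ and $0$ otherwise. A function is called odd or even according to its parity under $X\to1/X$. Finally,

$$\varphi=\prod_{n\ge1}(1-q^n),\qquad \Theta(X)=\prod_{n\ge1}(1-q^nX)(1-q^n/X),\qquad \Xi(X)=\prod_{n\ge1}(1-\epsilon^{2n-1}X)(1-\epsilon^{2n-1}/X).$$

Thus $\Theta(1)=\varphi^2$ and

$$\log\Theta=-\sum_{n\ge1}\frac{q^n\gamma_n}{n(1-q^n)},\qquad \log\Xi=-\sum_{n\ge1}\frac{\epsilon^n\gamma_n}{n(1-q^n)}. \tag{1.2}$$

## 2 Results on Severi degrees from [T], [KST] and [BM]

This section recalls two ways of counting nodal curves on a toric surface.

**Theorem 2.1** ([T, KST]). *If $L$ is $\delta$-very ample, the number of $\delta$-nodal curves in a general $\mathbb P^\delta\subset|L|$ is $T_\delta$. The polynomials $T_\delta$ satisfy* (1.1) *with universal series $B_1,B_2\in1+q\mathbb Q[[q]]$.*

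Fix integers $0\le m<\min(a,b)$, and remove the corner $x+y<m$ from the rectangle $[0,b]\times[0,a]$. For $m=0$ the polygon defines $\mathbb P^1\times\mathbb P^1$ with a line bundle $L$. For $m>0$ it defines the blow-up at a point, with the line bundle $L-mE$, where $E$ is the exceptional curve.

Let $N^\delta_{a,b,m}$ count the $\delta$-nodal curves in this linear system that contain no toric boundary curve and pass through the appropriate number of general points. Reducible curves are allowed. Put

$$N_{a,b,m}=\sum_{\delta\ge0}N^\delta_{a,b,m}s^\delta .$$

Suppose that all sides of the polygon have lattice length at least $\delta$. Then the line bundle is $\delta$-very ample [DR], and the curves containing a boundary curve have codimension greater than $\delta$. Hence $N^\delta_{a,b,m}=T_\delta$.

The blow-up lowers $\chi(L)$ by $t_m$, raises $LK$ by $m$, and lowers $K^2$ by $1$. Therefore, for $m\ge1$ and $a,b\ge2m$,

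$$\frac{N_{a,b,m}}{N_{a,b,0}}\equiv\Big(\frac qs\Big)^{t_m}\frac{B_2^m}{B_1}\pmod{q^{m+1}}. \tag{2.1}$$

We next describe the floor diagrams of this polygon. There are floors $1,\dots,a$ and gaps $0,\dots,a$, with floor $i$ lying between gaps $i-1$ and $i$. An *edge* is a pair $(J,w)$ of a nonempty interval $J$ of gaps and a weight $w\ge1$, where $w=1$ if $J$ contains $0$ or $a$.

A *marked floor diagram* consists of an $m$-element subset $I\subset\{1,\dots,a\}$ and, for each gap $l$, a finite ordered list of edges with $l\in J$. Repetitions are allowed. For each $l$, the edges from all the lists that cover $l$ must have total weight

$$d_l(I)=b-\#\{i\in I: i>l\}.$$

The multiplicity of the diagram is $\prod w^2$, and its cogenus is

$$\sum_{i\in I}i-t_m+\sum(w|J|-1).$$

In the language of [BM], $I$ is the set of floors with a slanted left end. The $l$-th list records, in order, the edges whose marks lie in gap $l$.

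**Theorem 2.2** ([BM]; see [AB, LO] for the version with reducible curves). *For $\delta<a$, the number $N^\delta_{a,b,m}$ is the sum of the multiplicities of the marked floor diagrams of cogenus $\delta$.*

## 3 From floor diagrams to a Calogero–Moser chain

We now let $b$, and then $a$, tend to infinity. Define

$$F_l(x_0,\dots,x_a)=\sum_{(J,w):\ l\in J}w^2s^{w|J|-1}\prod_{j\in J}x_j^w=x_l+O(s).$$

The generating function of the lists in gap $l$ is $(1-F_l)^{-1}$. So Theorem 2.2 reads

$$N_{a,b,m}\equiv\sum_I s^{\sum_{i\in I}i-t_m}\,\big[x^{d(I)}\big]\prod_{l=0}^a\frac1{1-F_l}\pmod{s^a}, \tag{3.1}$$

where $[x^d]$ extracts the coefficient of $\prod_l x_l^{d_l}$.

The system $F_0=\dots=F_a=1$ has a unique solution $x^*$ with $x_l^*\in1+s\mathbb Q[[s]]$. It is found by iterating $x_l\mapsto1-(F_l-x_l)$. Put

$$z_i^{(a)}=s^i\,x_0^*x_1^*\cdots x_{i-1}^*,\qquad i=1,\dots,a.$$

**Proposition 3.1.** *If $\delta<a$ and $b>m+2\delta$, then*

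$$\frac{N_{a,b,m}}{N_{a,b,0}}\equiv s^{-t_m}e_m\big(z^{(a)}_1,\dots,z^{(a)}_a\big)\pmod{s^{\delta+1}}.$$

*Proof.* Discard the terms of $F_l$ of order greater than $\delta$ in $s$, and write $d=d(I)$, so that $d_l>2\delta$. An edge with $w|J|-1=c\ge1$ has $w\le2c$. Hence, up to order $s^\delta$, the coefficients of $\prod(1-F_l)^{-1}$ are linear combinations of products $\prod x_l^{n_l}(1-x_l)^{-k_l}$ with $n_l\le2\delta$ and $k_l\ge1$.

After multiplication by $\prod x_l^{-d_l-1}dx_l$, such a product has poles only at $x_l=0$ and $x_l=1$, and none at infinity. We can therefore trade the residues at $0$ for those at $1$:

$$\big[x^d\big]\prod_l\frac1{1-F_l}\equiv\oint_{|x_l-1|=1/2}\ \prod_l\frac{dx_l}{2\pi i\,x_l^{d_l+1}(F_l-1)}\equiv\frac1{\mathcal J}\prod_l(x_l^*)^{-d_l}\pmod{s^{\delta+1}}.$$

In the second step we take $s$ small and evaluate the residue at the simple common zero of the $F_l-1$. The factor $\mathcal J=\det(x_j\,\partial F_l/\partial x_j)(x^*)=1+O(s)$ does not depend on $d$. Moreover,

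$$s^{\sum_{i\in I}i}\prod_l(x_l^*)^{-d_l(I)}=\prod_l(x_l^*)^{-b}\prod_{i\in I}z_i^{(a)} .$$

Insert this into (3.1) and divide by the case $m=0$. ∎

The linear dependence of the logarithm on the widths $d_l$, which is visible in this proof, goes back to [BCK, Li].

The end gaps $0$ and $a$ act as two walls, and the second one decouples as $a\to\infty$. Put

$$f(x)=\sum_{w\ge1}w^2x^w=\frac{x(1+x)}{(1-x)^3},\qquad\text{so that}\quad f(1/x)=-f(x).$$

**Theorem 3.2.** *The system*

$$\sum_{j\ge1}z_j=s,\qquad \sum_{j\ge1,\ j\ne k}f(z_j/z_k)=z_k\qquad(k\ge1) \tag{3.2}$$

*has exactly one solution with $z_k\in q^k(1+\epsilon\mathcal R)$ for all $k$. For this solution and every $m\ge1$,*

$$q^{-t_m}e_m(z_1,z_2,\dots)\equiv B_2^m/B_1\pmod{q^{m+1}}. \tag{3.3}$$

*Proof.* Define $F_l^\infty$ like $F_l$, but using all finite intervals $J\subset\mathbb Z_{\ge0}$, with $w=1$ when $0\in J$. The map $x_l\mapsto1-(F_l^\infty-x_l)$ is an $\epsilon$-adic contraction. So the system $F_l^\infty=1$ $(l\ge0)$ has a unique solution $x^\infty$ with entries in $1+\epsilon\mathcal R$.

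In the variables $z_i=s^ix_0\cdots x_{i-1}$, the equation $sF_l^\infty=s$ becomes

$$\sum_{j>l}z_j+\sum_{1\le i\le l<j}f(z_j/z_i)=s .$$

The case $l=0$ is the first equation in (3.2). The difference of the cases $l=k$ and $l=k-1$ is the second. This proves existence and uniqueness.

An edge covering $c+1$ gaps carries a factor $s^c$. By induction on $c$, we get $x_l^*\equiv x_l^\infty\pmod{s^{c+1}}$ whenever $l+c<a$. Modulo $s^{m+1}$, the series $s^{-t_m}e_m$ involves only the $x_l$ with $l<2m$. So for large $a$ we may replace $z^{(a)}$ by $z$ in Proposition 3.1 with $\delta=m$. Comparison with (2.1) gives (3.3). ∎

The equations (3.2) describe the equilibrium of a Calogero–Moser chain with positions $\log z_k$, pressed against an exponential wall.

## 4 From the chain to its tau function

In this section we compute $\prod_k(1-z_k\xi)$ explicitly.

For variables $X_1,\dots,X_m,Y_1,\dots,Y_m$, define

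$$\mathbb E_m[F]=\frac1{m!^2}\,\mathrm{CT}\ F\prod_{i<j}\big(\gamma_1(X_i)-\gamma_1(X_j)\big)^2\big(\gamma_1(Y_i)-\gamma_1(Y_j)\big)^2\prod_i\frac{4-\gamma_1(X_i)^2}2\cdot\frac{2+\gamma_1(Y_i)}2 .$$

By Weyl's integration formula, this is an expectation over independent Haar-distributed matrices $g\in USp(2m)$ and $h\in SO(2m+1)$. The eigenvalues of $g$ are $X_i^{\pm1}$, and those of $h$ are $1$ and $-Y_i^{\pm1}$. Put

$$P_n=\sum_i\gamma_n(X_i)=\operatorname{tr}g^n,\qquad Q_n=\sum_i\gamma_n(Y_i)=(-1)^n(\operatorname{tr}h^n-1).$$

The tau function is $\tau(\xi)=\sum_{m\ge0}(-\xi)^m\tau_m$, where

$$\tau_m=q^{t_m}\,\mathbb E_m\left[\prod_{i=1}^mU(X_i)V(Y_i)\ \exp\left(-\sum_{n\ge1}\frac{q^n(P_n^2+Q_n^2)-2\epsilon^nP_nQ_n}{n(1-q^n)}\right)\right]. \tag{4.1}$$

In particular, $\tau_m\in q^{t_m}(1+\epsilon\mathcal R)$.

We will show that $\tau$ is the Fredholm determinant of an operator whose eigenvalues solve (3.2). Put

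$$\zeta(X)=-\frac{\Xi'(X)}{\Xi(X)}=\sum_{n\ge1}\frac{\epsilon^n\rho_n(X)}{1-q^n}=\epsilon\rho_1(X)U(X),\qquad \lambda=\zeta'.$$

For numerical $0<\epsilon<1$, the function $\zeta$ is meromorphic on $\mathbb C^\times$, with simple poles at $\epsilon q^{\mathbb Z}$. It is odd and satisfies $\zeta(qX)=\zeta(X)+1$. In the coordinate $Y=X/\epsilon$ we put

$$\eta(Y)=\zeta(\epsilon Y)-\frac12=\frac{1+Y}{2(1-Y)}+\sum_{n\ge1}\frac{q^n\rho_n(Y)}{1-q^n}=\frac{1+Y}{2(1-Y)}V(Y),\qquad \mu(Y)=\eta'(Y)=\lambda(\epsilon Y).$$

Then $\eta$ is odd and $\mu$ is even. Since $\eta(e^u)=-1/u+O(u)$, the function $\mu-\eta^2$ is regular at $Y=1$.

Let $\mathcal M$ be the module of odd elements of $\mathbb Q[X^{\pm1}][[\epsilon]]$. It has the topological $\mathcal R$-basis $\rho_1,\rho_2,\dots$. Define a map $\mathsf H$ from odd to even elements by

$$\mathsf H\rho_n=\frac{(1+q^n)\gamma_n-4\epsilon^n}{1-q^n}.$$

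Functions act by multiplication, and we define the following operators on $\mathcal M$:

$$\mathsf L=-\zeta\mathsf H,\qquad \mathsf M=\lambda-\zeta^2,\qquad \mathsf Z=\tfrac12(\mathsf L^2-\zeta^2),\qquad \mathsf P\rho_n=\frac{n^2\epsilon^n}{1-q^n}\,\zeta .$$

The operator $\mathsf P$ has rank one and trace $s$.

When these operators and their products are applied to some $\rho_n$, the resulting series converge for small $|\epsilon|$, uniformly near $|X|=1$. So identities between them can be checked for small numerical $\epsilon>0$.

**Proposition 4.1.** *We have*

$$[\mathsf L,\mathsf M]=2\mathsf Z,\qquad [\mathsf Z,\mathsf M]=\mathsf Z\mathsf L+\mathsf L\mathsf Z,\qquad [\mathsf Z,\mathsf L]=\mathsf P-\mathsf Z. \tag{4.2}$$

*Proof.* For $F$ holomorphic near the annulus $q\le|X|\le1$, put

$$F^\pm(X)=F(X)\pm F(1/X)\quad(|X|=1),\qquad \mathsf BF=\mathsf HF^--F^+ .$$

The functions

$$r_n=\frac{X^n+q^nX^{-n}-2\epsilon^n}{1-q^n}=\frac{\epsilon^n(\gamma_n(Y)-2)}{1-q^n}$$

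satisfy $r_n^-=\rho_n$ and $r_n^+=\mathsf H\rho_n$, so $\mathsf Br_n=0$. If $F(q/X)=F(X)$, then $F-F(\epsilon)$ is a convergent series in the $r_n$. Hence

$$\mathsf BF=-2F(\epsilon)\qquad\text{whenever }F(q/X)=F(X). \tag{4.3}$$

The function $\lambda-\zeta^2+\zeta=\mu-\eta^2+\frac14$ is holomorphic on the annulus and invariant under $X\to q/X$. Apply (4.3) to $F=(\lambda-\zeta^2+\zeta)r_n$, which vanishes at $X=\epsilon$. Here

$$F^-=(\mathsf M+\zeta\mathsf H)\rho_n,\qquad F^+=(\mathsf M\mathsf H+\zeta)\rho_n,$$

so $\mathsf H\mathsf M+\mathsf H\zeta\mathsf H=\mathsf M\mathsf H+\zeta$. Multiplying on the left by $\zeta$ gives $[\mathsf L,\mathsf M]=\mathsf L^2-\zeta^2$, which is the first relation. The second follows from it, because $2[\mathsf Z,\mathsf M]=[\mathsf L^2,\mathsf M]$.

Next apply (4.3) to $F=\lambda r_n$. The double zero of $r_n$ at $X=\epsilon$ cancels the pole of $\lambda$, and $F(\epsilon)=n^2\epsilon^n/(1-q^n)$. This gives $[\mathsf L,\lambda]=2\mathsf P$. Substituting $\lambda=\mathsf M+\mathsf L^2-2\mathsf Z$ yields the third relation. ∎

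Let $\mathsf Z_{jk}$ be the matrix of $\mathsf Z$ in the basis $\rho_n$. The Fredholm determinant $\det(1-\xi\mathsf Z)$ is defined by its expansion in principal minors.

**Proposition 4.2.** *We have $\mathsf Z_{jk}\in\epsilon^{j+k}\mathcal R$ and $\det(1-\xi\mathsf Z)=\tau(\xi)$.*

*Proof.* First, we record some product formulas. With $\Omega(Y)=(\gamma_1(Y)-2)\Theta(Y)^2$,

$$\begin{aligned}
\lambda(X)-\lambda(W)&=\epsilon\varphi^4\,(\gamma_1(X)-\gamma_1(W))\,\frac{\Theta(XW)\Theta(X/W)}{\Xi(X)^2\,\Xi(W)^2},\\
\lambda(X)-\mu(Y)&=-\varphi^4\,\frac{\Xi(XY)\,\Xi(X/Y)}{\Xi(X)^2\,\Omega(Y)},\\
\mu(Y)-\mu(W)&=-\varphi^4\,(\gamma_1(Y)-\gamma_1(W))\,\frac{\Theta(YW)\Theta(Y/W)}{\Omega(Y)\,\Omega(W)}.
\end{aligned} \tag{4.4}$$

The two sides of the first formula are elliptic in $X$, with the same zeros and poles and the same leading coefficient at $X=1/\epsilon$. The other two follow by substitution. Letting the two variables coincide, we obtain

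$$\lambda'(X)=\epsilon\varphi^6\,\frac{\rho_1(X)\Theta(X^2)}{\Xi(X)^4},\qquad \mu'(Y)=-\varphi^6\,\frac{\rho_1(Y)\Theta(Y^2)}{\Omega(Y)^2}. \tag{4.5}$$

Second, we find the kernel of $\mathsf Z$. By (1.2), the logarithmic derivatives of the middle formula in (4.4) are

$$\frac{\lambda'(X)}{\lambda(X)-\mu(Y)}=-\sum_{n\ge1}\frac{\epsilon^n\rho_n(X)(\gamma_n(Y)-2)}{1-q^n},\qquad \frac{\mu'(Y)}{\lambda(X)-\mu(Y)}=\sum_{n\ge1}\frac{\epsilon^n\gamma_n(X)\rho_n(Y)}{1-q^n}-2\eta(Y).$$

The first of these gives

$$r_n=\frac12\,\mathrm{CT}_W\frac{\lambda'(W)\rho_n(W)}{\lambda(W)-\mu(Y)}. \tag{4.6}$$

Since $\rho_k(Y)=\epsilon^{-k}X^k-\epsilon^kX^{-k}$ and $\mathrm{CT}\,\rho_k\eta=-(1+q^k)/(1-q^k)$, the second gives

$$\mathsf B\big(\rho_k(Y)\big)=\frac{4(\epsilon^k\gamma_k(X)-1-q^k)}{1-q^k}=-2\,\mathrm{CT}_Y\frac{\rho_k(Y)\mu'(Y)}{\lambda(X)-\mu(Y)}. \tag{4.7}$$

Now $(\zeta r_n)^-=\zeta\mathsf H\rho_n$ and $(\zeta r_n)^+=\zeta\rho_n$. Together with $\mathsf Br_n=0$, this shows that

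$$2\mathsf Z\rho_n=\zeta\,\mathsf B(\zeta r_n)=\zeta\,\mathsf B(\eta r_n).$$

The function $\eta r_n$ is holomorphic on the annulus and odd in $Y$, so it is a convergent series in the $\rho_k(Y)$. By (4.6) and (4.7), we conclude that $\mathsf Z\rho(X)=\mathrm{CT}_W\,\mathcal K(X,W)\rho(W)$ with

$$\mathcal K(X,W)=-\frac12\,\zeta(X)\lambda'(W)\ \mathrm{CT}_Y\frac{\eta(Y)\mu'(Y)}{(\lambda(X)-\mu(Y))(\lambda(W)-\mu(Y))}.$$

The poles at $Y=1$ cancel in this expression, by (4.4) and (4.5).

In each of $\zeta(X)$, $\lambda'(X)$, $\Xi(X)$ and $\Xi(XY^{\pm1})^{-1}$, the coefficient of $X^j$ is divisible by $\epsilon^{|j|}$. This property is preserved under products. As $\mathcal K=-\frac12\sum\mathsf Z_{jk}\rho_j(X)\rho_k(W)$, the first assertion follows.

Third, we compute the determinant. The sum of the principal $m\times m$ minors of $\mathsf Z$ is $\frac1{m!}\mathrm{CT}\det\mathcal K(X_i,X_j)$. By Andréief's identity it equals

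$$\frac1{m!^2}\,\mathrm{CT}\ \prod_{i=1}^m\Big(-\tfrac12\zeta\lambda'\Big)(X_i)\,(\eta\mu')(Y_i)\ \left(\det\frac1{\lambda(X_i)-\mu(Y_j)}\right)^2 .$$

By Cauchy's formula and (4.4), the squared determinant is the product of the two squared Vandermonde determinants in the definition of $\mathbb E_m$ and

$$q^{t_m-m}\varphi^{-8m}\prod_i\Xi(X_i)^4\,\Omega(Y_i)^2\ \frac{\prod_{i<j}\prod_\pm\Theta(X_iX_j^{\pm1})^2\,\Theta(Y_iY_j^{\pm1})^2}{\prod_{i,j}\prod_\pm\Xi(X_iY_j^{\pm1})^2}.$$

By (4.5),

$$-\tfrac12\zeta\lambda'\,\Xi^4=q\varphi^6\,\frac{4-\gamma_1^2}2\,\Theta(X^2)\,U,\qquad \eta\mu'\,\Omega^2=\varphi^6\,\frac{2+\gamma_1}2\,\Theta(Y^2)\,V.$$

The powers of $\varphi$ combine to $\varphi^{4m}=\Theta(1)^{2m}$. The sum of minors is therefore

$$q^{t_m}\,\mathbb E_m\left[\prod_iU(X_i)V(Y_i)\prod_{i,j=1}^m\prod_\pm\frac{\Theta(X_iX_j^{\pm1})\,\Theta(Y_iY_j^{\pm1})}{\Xi(X_iY_j^{\pm1})^2}\right].$$

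This is (4.1), by (1.2) and the identity $\gamma_n(XW)+\gamma_n(X/W)=\gamma_n(X)\gamma_n(W)$. ∎

**Theorem 4.3.** *The solution of* (3.2) *satisfies $\prod_{k\ge1}(1-z_k\xi)=\tau(\xi)$. That is, $e_m(z_1,z_2,\dots)=\tau_m$ for all $m$.*

*Proof.* Since $\tau_m\in q^{t_m}(1+\epsilon\mathcal R)$, the Newton polygon gives a factorization $\tau(\xi)=\prod_k(1-z_k\xi)$ with $z_k\in q^k(1+\epsilon\mathcal R)$. By the uniqueness in Theorem 3.2, it suffices to show that these $z_k$ satisfy (3.2).

We first diagonalize $\mathsf Z$. Write $\mathsf Z_{jk}=\epsilon^{j+k}\mathsf G_{jk}$. The leading $m\times m$ minor of $\mathsf G$ is congruent to $q^{-t_m}\tau_m$ modulo $q$, so it is a unit.

The operator $\mathsf Z$ is completely continuous over $\mathbb Q((\epsilon))$. Hence each $z_n$ is an eigenvalue [Se]. Let $\sum_j\epsilon^{-j}\psi_j\rho_j$ be an eigenvector, scaled so that the $\psi_j$ lie in $\mathcal R$ and are not all divisible by $\epsilon$. The eigenvalue equation is

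$$z_n\psi_j=q^j(\mathsf G\psi)_j .$$

It shows that $\psi_j\in q^{j-n}\mathcal R$ for $j>n$, and that $(\mathsf G\psi)_j\in q\mathcal R$ for $j<n$. If $\psi_n$ were divisible by $\epsilon$, the invertibility of the leading block of size $n-1$ would force $\psi\equiv0\pmod\epsilon$. So $\psi_n$ is a unit.

Consequently the eigenvector $\sum_j\epsilon^{n-j}\psi_j\rho_j$ lies in $\mathcal M$ and is congruent to $\psi_n\rho_n$ modulo $\epsilon$. These eigenvectors therefore form a topological basis of $\mathcal M$.

Now write (4.2) in this basis. The third relation gives

$$\mathsf P_{kk}=z_k,\qquad \mathsf P_{jk}=(z_j-z_k)\mathsf L_{jk}\quad(j\ne k).$$

Thus $\sum_kz_k=\operatorname{tr}\mathsf P=s$. As $\mathsf P$ has rank one, $\mathsf P_{jk}\mathsf P_{kj}=z_jz_k$. Combining this with the second relation, we get for $j\ne k$

$$\mathsf L_{jk}\mathsf L_{kj}=-\frac{z_jz_k}{(z_j-z_k)^2},\qquad \mathsf M_{jk}=\frac{z_j+z_k}{z_j-z_k}\,\mathsf L_{jk}.$$

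The diagonal entries of the first relation are then

$$2z_k=\sum_{j\ne k}(\mathsf L_{kj}\mathsf M_{jk}-\mathsf M_{kj}\mathsf L_{jk})=2\sum_{j\ne k}\frac{z_jz_k(z_j+z_k)}{(z_k-z_j)^3}=2\sum_{j\ne k}f(z_j/z_k).$$

This proves (3.2). ∎

## 5 From the tau function to $B_1$ and $B_2$

It remains to normalize $\tau_m$ and let $m$ tend to infinity. We use the following theorem on random matrices.

**Theorem 5.1** ([DS, HR]). *Let $\xi_1,\xi_2,\dots$ be independent standard Gaussian variables, and let $\nu_n=(1+(-1)^n)/2$. For all large $m$, any fixed joint moment of the traces $\operatorname{tr}g^n$, $g\in USp(2m)$, equals the corresponding moment of the variables $\sqrt n\,\xi_n-\nu_n$. The same holds for $\operatorname{tr}h^n$, $h\in SO(2m+1)$, with the variables $\sqrt n\,\xi_n+\nu_n$.*

So, on any fixed polynomial and for large $m$, the variables $P_n$, $Q_n$ behave as independent Gaussians of variance $n$. Their means are $-\nu_n$ and $1-\nu_n$, respectively. Put

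$$C_m=q^{-t_m}e^{-m(u_0+v_0)}.$$

**Proposition 5.2.** *As $m\to\infty$, the series $C_m\tau_m$ converges $\epsilon$-adically to*

$$\Gamma=\exp\sum_{n\ge1}\frac1{2n}\left(\frac{(1+q^n)(\alpha_n^2+\beta_n^2)+4\epsilon^n\alpha_n\beta_n}{1-q^n}-1\right).$$

*Proof.* By (4.1),

$$C_m\tau_m=\mathbb E_m\left[\prod_{n\ge1}\exp\left(u_nP_n+v_nQ_n-\frac{q^n(P_n^2+Q_n^2)-2\epsilon^nP_nQ_n}{n(1-q^n)}\right)\right].$$

The definitions of $U$ and $V$ give $u_n\in\epsilon^n\mathcal R$ and $v_n\in q^n\mathcal R$. Hence each coefficient in $\epsilon$ of the integrand is a polynomial in the $P_n$, $Q_n$ that does not depend on $m$. By Theorem 5.1, the limit exists and is a product of Gaussian integrals, one for each $n$.

The squares of the two means add up to $1$. Therefore the $n$-th integral is

$$\int_{\mathbb R^2}\exp\left(-\frac{p^{T}Ap}{2n}+\frac{\alpha_np_1+\beta_np_2}n-\frac1{2n}\right)\frac{dp_1\,dp_2}{2\pi n},\qquad A=\frac1{1-q^n}\begin{pmatrix}1+q^n&-2\epsilon^n\\-2\epsilon^n&1+q^n\end{pmatrix}.$$

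We have $\det A=1$, and $A^{-1}$ is obtained from $A$ by changing the sign of the off-diagonal entries. Completing the square gives the $n$-th factor of $\Gamma$. ∎

*Proof of Theorem 1.1.* By (3.3) and Theorem 4.3,

$$C_m\tau_m\equiv\big(B_2\,e^{-u_0-v_0}\big)^m/B_1\pmod{q^{m+1}}.$$

The left side converges to the unit $\Gamma$. Taking the ratio of consecutive terms gives $B_2=e^{u_0+v_0}$, and then $B_1=1/\Gamma$. ∎

**Remark 5.3.** As a check, we expand the result through order $q^3$. One finds

$$u_0=q+\tfrac32q^2-\tfrac83q^3+\cdots,\qquad v_0=4q-12q^2+\tfrac{208}3q^3+\cdots .$$

The terms of $\log\Gamma$ that contribute to this order are the following.

| $n$ | term |
|---|---|
| $1$ | $\frac32q+5q^2-\frac{69}2q^3$ |
| $2$ | $-\frac12q+\frac34q^2+\frac{17}2q^3$ |
| $3$ | $-\frac{15}2q^3$ |
| $4$ | $-\frac14q^2$ |
| $6$ | $-\frac16q^3$ |

Hence

$$\log B_1=-q-\tfrac{11}2q^2+\tfrac{101}3q^3+\cdots,\qquad \log B_2=5q-\tfrac{21}2q^2+\tfrac{200}3q^3+\cdots,$$

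in agreement with Göttsche's coefficients quoted in Section 1.

**Remark 5.4.** For small $|\epsilon|$, the functions $U$ and $V$ are holomorphic and close to $1$ on $\frac12\le|X|\le2$. So $u_n$ and $v_n$ are $O(2^{-n})$ uniformly in $\epsilon$, and Theorem 1.1 shows that $B_1$ and $B_2$ converge near $q=0$.

**Remark 5.5.** Göttsche and Shende [GS] introduced refined series $B_1(y,q)$, $B_2(y,q)$. The solution in Section 4 is specific to $y=1$, and we do not treat the refined case.
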